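\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\dem}{\noindent{\bf Proof.\ }}
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{On the distribution of the zeros of the partial sums of the Riemann zeta function to the left of the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Let $D_N(\sigma)$ be the number of zeros per unit height of $\sum_{n\le N}n^{-s}$ in $\Re s<\sigma$.
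We prove that $D_N(-y)\sim 1/(4\pi y)$ whenever $y\to\infty$ and $y/N\to0$, and that the zeros at this distance have all the correlations of the Bergman determinantal process. We also find the limits for fixed $y$ and for $y$ proportional to $N$.
\end{center}

\section{Statement of the results and outline of the proof}\label{s1}

Write $\zeta_N(s)=\sum_{n\le N}n^{-s}$, and let $\rho$ run through its zeros, listed with multiplicity. Put
$$
D_N(\sigma)=\lim_{T\to\infty}\frac1T\,\#\{\rho:\ \Re\rho<\sigma,\ 0<\Im\rho\le T\}.
$$
Let $\Hp=\{z:\Re z>0\}$. For $y\ge1$ and $\Phi$ continuous with compact support in $\Hp^k$, put
$$
C_{N,y}(\Phi)=\lim_{T\to\infty}\frac1T\int_0^T\sum_{\rho_1,\dots,\rho_k}
\Phi\Bigl(\frac{\frac12+i\tau-\rho_1}{y},\dots,\frac{\frac12+i\tau-\rho_k}{y}\Bigr)\,d\tau,
$$
where $\rho_1,\dots,\rho_k$ are distinct entries of the list. Both limits exist, as recalled below.

\begin{theo}\label{t1}
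Suppose that $y=y(N)\to\infty$ and $y/N\to0$. Then
$$
D_N(\tfrac12-y)\sim\frac1{4\pi y},
$$
and for every $k\ge1$ and every $\Phi$,
$$
C_{N,y}(\Phi)\longrightarrow\int_{\Hp^k}\Phi(z_1,\dots,z_k)\,
\det\Bigl(\frac1{\pi(z_i+\bar z_j)^2}\Bigr)_{i,j\le k}\,d^2z_1\cdots d^2z_k .
$$
\end{theo}

The limit is the determinantal process of Peres and Vir\'ag \cite{PV}, transported to the half-plane. It also describes the eigenvalues of a large random unitary matrix with one row and one column deleted \cite{Kr}.

Different laws appear at the two ends of the range. Let $f$ be the Steinhaus random function: it is completely multiplicative, and the $f(p)$ are independent and uniform on the unit circle. Set
$$
\omega_A(t)=\prod_{p\le e^A}\frac{1-1/p}{|1-f(p)p^{-1/2-it}|^2}.
$$
As $A\to\infty$, the measures $\sqrt{\log A}\,\omega_A(t)\,dt$ converge in probability to an almost surely non-zero random measure $\mu_\infty$, the critical chaos of $f$. The convergence holds against every continuous function that is $O(t^{-2})$ at infinity (\cite[Theorem 1.1 and Corollary 1.2]{GW}, following \cite{SW}). Let also $\epsilon_0,\epsilon_1,\dots$ be independent and uniform on the unit circle, and let $\Lambda(r)$ be the expected number of zeros of $\sum_j\epsilon_jq^j$ in $|q|<r$.

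\begin{theo}\label{t2}
Fix $x>0$ and let $N\to\infty$. Then
$$
D_N(\tfrac12-x)\longrightarrow\frac{x}{2\pi}\,\E\,\frac{\int(x^2+t^2)^{-2}\mu_\infty(dt)}{\int(x^2+t^2)^{-1}\mu_\infty(dt)},
\qquad
N\,D_N(-xN)\longrightarrow\frac{\Lambda(e^{-x})}{2\pi}.
$$
Moreover $\Lambda(r)=0$ for $r\le\frac12$, and $\log\Lambda(\frac12+\delta)\sim-(\log\delta)^2/(4\log2)$ as $\delta\to0^+$.
\end{theo}

In particular, the frequency of the zeros in $\Re s<0$ tends to a positive finite limit.

Balazard and Vel\'asquez Casta\~n\'on \cite{BV}, extending the case of prime $N$ treated in \cite{BFFW}, proved that $\inf\Re\rho\sim-N\log2$. Theorem \ref{t2} gives the frequency of the zeros they found. Mora \cite{Mora} showed that the real parts are dense in an interval for large $N$. Gonek and Ledoan \cite{GL} showed that there are $(T/2\pi)\log N+O(N)$ zeros up to height $T$ and that their mean real part is $0$. Yet Dubon \cite{Du} proved that all but a vanishing proportion lie near $\Re s=\frac12$, so that $D_N(\sigma)=o(\log N)$ for $\sigma<\frac12$. Theorem \ref{t1} shows how the mean is restored: the density $dy/(4\pi y^2)$ on $1<y<N$ has first moment $(\log N)/4\pi$. As in \cite{Du}, we let $T$ tend to infinity before $N$, and we claim no uniformity in the height.

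We turn to the proof. For $1\le y\le N$ put
$$
\ell=\log\log N,\qquad v=\erf\Bigl(\frac{\log(ey)}{2\sqrt\ell}\Bigr),\qquad
Z_N(z)=\sqrt{\frac yv}\,\sum_{n\le N}\frac{f(n)}{\sqrt n}\Bigl(\frac nN\Bigr)^{yz}\quad(z\in\Hp).
$$
Given a measure $\mu$ on $\mathbb R$, let $Z_\mu$ be the holomorphic function on $\Hp$ which, conditionally on $\mu$, is centred circular Gaussian with
$$
\E\bigl[Z_\mu(z)\overline{Z_\mu(z')}\mid\mu\bigr]=\frac1{2\pi}\int\frac{\mu(dt)}{(z+it)(\bar z'-it)}.
$$
We consider three regimes, each with its limit function $Z$:
\begin{center}
\begin{tabular}{lll}
(a) & $y=1$, & $Z=\pi^{1/4}Z_{\mu_\infty}$;\\
(b) & $y\to\infty$ and $y/N\to0$, & $Z=Z_{dt}$, with covariance $1/(z+\bar z')$;\\
(c) & $y=N$, & $Z(z)=\sum_{j\ge0}\epsilon_je^{-jz}$.
\end{tabular}
\end{center}

\begin{prop}\label{p1}
In each regime, as $N\to\infty$: (i) $Z_N\to Z$ in law, for locally uniform convergence on $\Hp$; (ii) $\E|Z_N(z)|^{4/3}\ll1$ locally uniformly in $z$; (iii) $\E\bigl|\log|Z_N(x)|\bigr|^k\ll_{x,k}1$ for all $x>0$ and $k\ge1$.
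\end{prop}

Part \textit{(i)} is close to known limit theorems for $\sum f(n)$. These are due to Gorodetsky and Wong \cite{GW} for long intervals, and to Soundararajan and Xu \cite{SX} and Harper, Soundararajan and Xu \cite{HSX} for short ones; a functional version is in \cite{Mov}. The factor $v$ was found in \cite{HSX}. For Dirichlet series with independent coefficients, the Peres--Vir\'ag process appears in \cite{BDIM}. But convergence in law cannot bound a mean number of zeros from above. That requires \textit{(iii)}, which is the main new estimate. To prove it we need \textit{(i)} with rates and lower tail bounds that are uniform in $y$, so we prove all three parts in full.

Let us deduce the theorems. When $f(n)=n^{-i\tau}$, the zeros of $Z_N$ are the points $(\frac12+i\tau-\rho)/y$. By Hurwitz's theorem, the sum of $\Phi$ over $k$-tuples of zeros is continuous on the space of non-zero holomorphic functions. The Kronecker--Weyl theorem therefore shows that $C_{N,y}(\Phi)$ exists and equals the expectation of this sum for $Z_N$. By Jensen's formula, the number of zeros of $Z_N$ in a compact set is
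$$
\ll\log^+\max_{K}|Z_N|+\log^-|Z_N(1)|
$$
for some larger compact $K\subset\Hp$, where $\log^\pm u=\max(0,\pm\log u)$. All moments of the right side are bounded, by \textit{(ii)}, subharmonicity and \textit{(iii)}. Hence, in each regime, $C_{N,y}(\Phi)$ tends to the corresponding expectation for $Z$. In regime (b), comparing covariances gives
$$
Z(z)=\frac{\sqrt2}{z+1}\sum_{j\ge0}\xi_j\Bigl(\frac{z-1}{z+1}\Bigr)^j
$$
in law, with independent standard complex Gaussians $\xi_j$. By \cite[Theorem 1]{PV}, the zeros of $\sum\xi_jq^j$ are determinantal with the Bergman kernel of the disc. The Bergman kernel of $\Hp$ is $1/(\pi(z+\bar z')^2)$, so the second assertion of Theorem \ref{t1} follows.

Next, the function $J_N(\sigma)=\E\log|\sum_{n\le N}f(n)n^{-\sigma}|$ is convex. By Jessen and Tornehave \cite[Theorem 31]{JT} (see also \cite[\S3]{Du}), $D_N(\sigma)$ exists and $2\pi D_N(\sigma)=\log N+J_N'(\sigma-0)$. For the convex function $j_N(x)=\E\log|Z_N(x)|$ this reads
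$$
2\pi y\,D_N(\tfrac12-yx)=-j_N'(x+0).
$$
By \textit{(i)} and \textit{(iii)}, $j_N(x)\to j(x)=\E\log|Z(x)|$ for all $x>0$. Convexity gives $j_N'(x_N+0)\to j'(x)$ whenever $x_N\to x$ and $j'(x)$ exists. Up to additive constants, $j(x)$ equals
$$
\tfrac12\,\E\log\int\frac{\mu_\infty(dt)}{x^2+t^2},\qquad-\tfrac12\log x,\qquad\int_0^{e^{-x}}\Lambda(r)\,\frac{dr}r
$$
in regimes (a), (b), (c) respectively, the last by Jensen's formula. Differentiating gives the three formulas for $D_N$. The continuity of $\Lambda$ and its behaviour near $\frac12$ are established in \S\ref{s7}. Proposition \ref{p1} is proved in \S\ref{s6}, using \S\S\ref{s2}--\ref{s5}.

For comparison, at the opposite edge of the strip Montgomery \cite{Mont} found zeros with $\Re\rho>1+(4/\pi-1-o(1))\ell/\log N$. Below, $c$ is a positive constant that may vary from line to line.

\section{Small values of polynomials in Steinhaus variables}\label{s2}

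In \S\ref{s6}, the following crude bounds cover the events that are too rare to be seen by a central limit theorem. Here $\|\cdot\|_k$ is the $L^k$ norm, and constants may depend on $k\ge1$.

\begin{prop}\label{p2}
(i) If $Q$ is a polynomial in the $f(p)$ of total degree at most $d$, where $d\ge1$, and $\E|Q|^2=1$, then $\|\log^-|Q|\|_k\ll d^2$.

(ii) Let $H\ge10$ and $Q=\sum_{n\le N}b_nf(n)$, with $b_N=1$ and $|b_n|\le e^{-(N-n)/H}$. Then $\|\log^-|Q|\|_k\ll(\log H)^2$.

(iii) If a random variable $X$ satisfies $\Pb(|X|\le\eps)\ll\eps^c+\delta$ for all $\eps>0$, then
$$\E(\log^-|X|)^k\ll1+\delta^{1/2}\|\log^-|X|\|_{2k}^k.$$
\end{prop}

\dem \textit{(i)} Take $z_p$ uniform in the disc $|z|\le\frac12$, independent of each other and of $f$. For $|\xi|<2$, let $g(\xi)$ be the value of $Q$ when each $f(p)$ is replaced by
$$
\frac{z_p+\xi f(p)}{1+\bar z_p\xi f(p)}.
$$
For fixed $\xi$ these variables are independent and rotation invariant, so distinct monomials in them are orthogonal. If $|\xi|=1$ they have modulus $1$, and $g(\xi)$ has the law of $Q$. If $|\xi|=\frac32$ their modulus is at most $8$. Hence $M=\max(1,\max_{|\xi|\le5/4}|g|)$ satisfies $\E M^2\ll64^d$, and $\|\log M\|_k\ll d$.

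Since $\E|z_p|^{2j}\ge8^{-j}$, we have $\E|g(0)|^2\ge8^{-d}$. The law of $(z_p)$ is log-concave, so the Carbery--Wright inequality \cite[Theorem 8]{CW} gives $\Pb(|g(0)|\le\eps\|g(0)\|_2)\ll d\eps^{1/d}$. Thus $\|\log^-|g(0)|\|_k\ll d^2$.

The function $u=\log(M/|g|)\ge\log^-|g|$ is non-negative and superharmonic in $|\xi|<\frac54$. Its $L^k$ norm on the unit circle is $\ll u(0)$, because this holds for positive harmonic functions and for each Green function. Take $k$-th powers and expectations.

\textit{(ii)} Nazarov's form of Tur\'an's lemma \cite{Na} says that a polynomial $\sum q_jz^{e_j}$ with $m$ terms satisfies $\sum|q_j|\le(C/|E|)^{m-1}\sup_E|\sum q_jz^{e_j}|$ for every subset $E$ of the unit circle of positive measure, with $C$ absolute. Consequently, for each non-zero coefficient $q_i$,
\begin{equation}\label{naz}
\Bigl\|\log^-\bigl|q_i^{-1}\textstyle\sum_j q_jf(p)^{e_j}\bigr|\Bigr\|_k\ll m.
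\end{equation}
Let $\lambda\ge(\log H)^2$ and $K=2H\lambda$. Let $Q_0$ be the part of $Q$ with $n>N-K$, so that $|Q-Q_0|\le e^{-\lambda}$. Choose distinct primes $p_1,\dots,p_r$ dividing $N$, with $r\ll\log H$, such that $\prod p_i^{v_{p_i}(N)}$ is either $N$ or at least $2H$. Form $Q_i$ from $Q_{i-1}$ by keeping the terms with $v_{p_i}(n)=v_{p_i}(N)$. Then $|Q_r|\ge1-\sum_{j\ge1}e^{-2j}>\frac12$.

A valuation takes $O(\log K)$ values on an interval of length $K$. Applying \eqref{naz} in the variable $f(p_i)$ gives $\|\log^-|Q_{i-1}/Q_i|\|_{k+1}\ll\log K$. Summing over $i$ and using Markov's inequality,
$$
\Pb(|Q|\le e^{-\lambda})\le\Pb(|Q_0|\le2e^{-\lambda})\ll\bigl(\lambda^{-1}\log H\,\log(H\lambda)\bigr)^{k+1}.
$$
Integrate this against $\lambda^{k-1}d\lambda$.

\textit{(iii)} The event $|X|^c>\delta$ contributes $O(1)$. Its complement has probability $O(\delta)$, and there we use the Cauchy--Schwarz inequality.\fin

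\section{Normal approximation of multiplicative sums}\label{s3}

Let $S=\sum_{m>1}b_mf(m)$ be a non-zero finite sum, and write $\|b\|$ for the $\ell^2$ norm. Let $\Delta$ be the Kolmogorov distance from $\sqrt2\,\Re S/\|b\|$ to the standard normal law. Let $\Gamma(b)$ be the operator norm of the matrix $(b_{ar})_{a,r>1}$. We use the martingale introduced by Harper \cite{Ha13}; part \textit{(i)} below is essentially in \cite{SX}.

\begin{prop}\label{p3}
(i) If $b$ is supported in $(N-K,N]$, with $K$ large and $K\le N/2$, then
$$
\Delta^5\ll\frac{K^2\|b\|_\infty^4}{\|b\|^4}\Bigl(\frac{K\log K}N+e^{-\frac12\sqrt{\log K}}\Bigr).
$$

(ii) Suppose that $b$ is supported on integers with at most $d$ prime factors, counted with multiplicity, and that $\Gamma(b)+\|b\|_\infty\le\eps\|b\|$ with $\eps\le1$. Then $\Delta^5\ll4^d\eps$.
\end{prop}

\dem Assume $\|b\|=1$. Let $P^+(m)$ be the largest prime factor of $m$, with $P^+(1)=1$. The sums $S_p=\sum_{P^+(m)=p}b_mf(m)$ are martingale differences, and $S_p^2$ also has conditional mean $0$. The conditional variances of the $\sqrt2\,\Re S_p$ therefore add up to
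$$
U=\sum_{(r,r')=1}f(r)\overline{f(r')}\,T(r,r'),\qquad T(r,r')=\sum_{P^+(a)>P^+(rr')}b_{ar}\overline{b_{ar'}},
$$
and $\E U=1$. The Heyde--Brown inequality (see \cite[Theorem 1]{Hae}) gives
$$
\Delta^5\ll\sum_p\E|S_p|^4+\Var U.
$$

\textit{(i)} The right side is $\ll\|b\|_\infty^4(E_1+E_2)$. Here $E_1$ counts solutions of $m_1m_2=m_3m_4$ in the interval with $m_1\ne m_3,m_4$, and $E_2$ counts pairs in the interval with the same largest prime factor.

A solution has the form $(ar,a'r',ar',a'r)$ with $0<|r-r'|<K/a$ and $0<|a-a'|<K/r$. In particular $a<K$. There are $O(K\log K)$ choices of $(a,r)$, and then $O(K^2/N)$ choices of $(a',r')$. So $E_1\ll K^3(\log K)/N$.

Put $Q=e^{\sqrt{\log K}}$. Pairs whose largest prime exceeds $Q$ number $O(K^2/Q)$. A $Q$-smooth integer in the interval has a divisor in $(\sqrt K,Q\sqrt K]$, so by Rankin's bound there are $O(KQ^{-1/2}\log Q)$ such integers. Hence $E_2\ll K^2Q^{-1/2}$.

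\textit{(ii)} We have $\E|S_p|^2\le|b_p|^2+\sum_{r>1}|b_{pr}|^2\le\eps^2$. Counting divisors gives $\E|S_p|^4\le4^d(\E|S_p|^2)^2$. Thus $\sum_p\E|S_p|^4\le4^d\eps^2$.

Also $\Var U\le\sum_{rr'>1}|T(r,r')|^2$. When $P^+(r')\le P^+(r)$, the condition on $a$ does not involve $r'$. By symmetry, therefore,
$$
\sum_{r,r'>1}|T(r,r')|^2\le2\,\Gamma(b)^2\sum_{a,r}|b_{ar}|^2\le2^{d+1}\eps^2.
$$
Let $\Gamma_0=(b_{ar}\mathbf 1_{P^+(a)>P^+(r)})_{a,r>1}$. The left side is the squared Hilbert--Schmidt norm of $\Gamma_0^*\Gamma_0$, so it is at least $\|\Gamma_0\|^4$. The remaining terms satisfy $\sum_{r>1}|T(r,1)|^2\le\|\Gamma_0\|^2\le2^{(d+1)/2}\eps$.\fin

\section{A Gaussian field under a barrier}\label{s4}

This section treats a Gaussian model for $\omega_A$, used in \S\ref{s5}. Barriers were brought to this subject in \cite{Ha20}, and the comparison of an upper barrier with a lower one follows \cite{HSX}. Brownian motions have variance $2r$ at time $r$. Such a motion stays below $x>0$ up to time $R$ with probability
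$$
\Pi_R(x)=\erf\bigl(x/(2\sqrt R)\bigr)\asymp\min(1,x/\sqrt R).
$$

\begin{prop}\label{p4}
Let $W$ be a Brownian motion, $b\ge1$, $x,R>0$ and $g(r)=\pm2\log(1+r/b^2)$. Then
$$
\Pb\bigl(W_r\le x+g(r)\text{ for all }r\le R\bigr)=e^{O(1/b)}\,\Pi_R(x).
$$
\end{prop}

\dem Let $\E'$ denote expectation conditional on $\max_{[0,R]}W\le x$. By the Cameron--Martin formula, the probability equals $\Pi_R(x)\,\E'\exp(-\frac12\int_0^Rg'\,dW-\frac14\int_0^Rg'^2)$, and $\int g'^2\ll b^{-2}$.

Under the conditioning, $u=x-W_r>0$ has density proportional to $e^{-(u-x)^2/4r}\psi(u)$, where $\psi(u)=(1-e^{-xu/r})\Pi_{R-r}(u)$. The function $\psi$ increases and $\psi(u)/u^2$ decreases. Comparing $\psi(u)$ with $\psi(x+\sqrt r)$, we see that the density of $W_r/\sqrt r$ at $s$ is $\ll(1+s^2)e^{-s^2/4}$. Now
$$
\int_0^Rg'\,dW=g'(R)W_R-\int_0^Rg''(r)W_r\,dr,\qquad |g'(R)|\sqrt R+\int_0^R|g''(r)|\sqrt r\,dr\ll\frac1b.
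$$
By convexity $\E'\exp|b\int g'dW|\ll1$. Jensen's inequality then gives both bounds.\fin

Let $B$ be a complex Brownian motion with $\E|B(u)|^2=u$, and fix $R\ge1$. Put
$$
X_r(t)=2\Re\int_1^{e^r}e^{-itu}\frac{dB(u)}{\sqrt u},\qquad W_r(t)=X_r(t)-2r,\qquad\nu(dt)=e^{X_R(t)-R}dt.
$$
When $\Pb$ is weighted by $e^{X_R(t)-R}$, the process $r\mapsto W_r(t)$ is a Brownian motion on $[0,R]$. For $b\ge1$, let $\nu_b^\pm$ be the restriction of $\nu$ to those $t$ for which $W_r(t)\le b\pm2\log(1+r/b^2)$ for all $r\le R$.

\begin{prop}\label{p5}
Let $b,Y\ge1$. (i) $\E\,\nu_b^\pm(dt)=e^{O(1/b)}\Pi_R(b)\,dt$.

(ii) We have $\nu=\nu_b^+$ on $[-Y,Y]$, except with probability $O(Yb^2e^{-b})$.

(iii) For deterministic $\omega\ge0$ supported in $[0,Y]$,
$$
\Var\int\omega\,d\nu_b^-\ll\Pi_R(b)^2\,(b^4e^b+Y^{3/4})\int\omega^2 .
$$
\end{prop}

\dem Part \textit{(i)} is Proposition \ref{p4}.

\textit{(ii)} Both $M_r(t)=\exp\int_1^{e^r}e^{-itu}u^{-1/2}dB(u)$ and $\partial_tM_r(t)$ are martingales in $r$. Their second moments are $e^r$ and $O(e^{3r})$, and $|M_r|^2=e^{X_r}$. We have
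$$
\sup_{|t|\le Y}|M_r|^2\le\int_{-Y}^Y\bigl(|M_r|^2+2|M_r\,\partial_tM_r|\bigr)dt.
$$
By Doob's inequality, the supremum of $e^{W_r(t)}$ over $|t|\le Y$ and $j\le r\le j+1$ has mean $O(Y)$. The exceptional probability is thus $\ll Ye^{-b}\sum_{j\ge0}(1+j/b^2)^{-2}\ll Yb^2e^{-b}$.

\textit{(iii)} Let $\beta(r)=b-2\log(1+r/b^2)$, and let $q(x)$ be the probability that a Brownian motion stays below $\beta+x$ on $[0,R]$. The function $q$ is increasing, and log-concave by Pr\'ekopa's theorem. Also $q(-\frac12)\gg q(0)$ by Proposition \ref{p4}. Hence $q(x)\le q(0)e^{O(|x|)}$.

Let $C(h)$ be the expected product of the densities of $\nu_b^-$ at $0$ and $h$. By stationarity and the Cauchy--Schwarz inequality, it suffices to prove
\begin{equation}\label{two}
C(h)\le q(0)^2\bigl(1+O(|h|^{-1/4})\bigr)\quad(|h|\ge1),\qquad\int_{-1}^1C(h)\,dh\ll b^4e^bq(0)^2.
\end{equation}

Let $|h|\ge1$. The covariance of $X_r(0)$ and $X_s(h)$ is $2\int_1^{e^{\min(r,s)}}\cos(hu)\,du/u$, of modulus at most $\eps=4/|h|$. A change of measure gives
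$$
C(h)\le e^\eps\,\Pb(U\le\beta+\eps,\ U'\le\beta+\eps),
$$
where $U,U'$ are jointly Gaussian Brownian motions with cross-covariances at most $\eps$. Let $\xi,\xi'$ be further independent standard normal variables. By Slepian's lemma, $(U+\sqrt\eps\,\xi,\,U'+\sqrt\eps\,\xi')$ is no more likely to stay below given barriers than two independent Brownian motions, both shifted by $\sqrt\eps\,\xi$. Therefore
\begin{equation}\label{slep}
C(h)\le e^\eps\,\Pb(\sqrt\eps\,\xi\le\eps^{1/4})^{-2}\ \E\,q(\eps+\eps^{1/4}-\sqrt\eps\,\xi)^2,
\end{equation}
which gives the first bound in \eqref{two}.

Let $|h|<1$ and $s=\min(R,\log(1/|h|))$. Condition on $B$ up to $e^s$, and put $d_t=\beta(s)-W_s(t)$. Only $d_0,d_h\ge0$ contribute. The later increments have cross-covariances at most $4$ in modulus. Since $\beta$ decreases, they must stay below $d_0$ and $d_h$ respectively. By the argument for \eqref{slep}, they contribute a factor $\ll(1+d_0)(1+d_h)/(1+R-s)$. The factor from the times up to $s$ is
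$$
e^{X_s(0)+X_s(h)-2s}=e^{2s+2\beta(s)-d_0-d_h}.
$$
Now $(1+d_0)(1+d_h)e^{-d_0-d_h}\ll e^{-d_0}+e^{-d_h}$, and $\E e^{-d_t}=e^{-s-\beta(s)}$. Hence
$$
C(h)\ll\frac{e^{s+\beta(s)}}{1+R-s}\le\frac{b^4e^be^s}{(1+s)^2(1+R-s)}.
$$
The integral over $|h|<1$ is $\ll b^4e^b/R$, and $q(0)^2\gg1/R$.\fin

\section{Mass of random Euler products}\label{s5}

In this section $N$ is large and $1\le y\le e^{\ell^2}$. Set
$$
w=(\log\ell)^2,\qquad P=N^{1/w},\qquad L=\log P,\qquad\mu(dt)=\omega_L(t)\,dt.
$$
The law of $\mu$ is translation invariant, and $\E\mu(dt)=dt$. Note that $v=\Pi_\ell(\log(ey))\gg\ell^{-1/2}$. We begin with a quantitative form of the coupling of Saksman and Webb \cite{SW}.

\begin{prop}\label{p6}
Let $A\le\sqrt L$ be large, $R=\log(L/A)$ and $T=\exp(A^{1/4})$. The field $X$ of \S\ref{s4} can be realized independently of $(f(p))_{p\le e^A}$ so that, except with probability $O(1/T)$,
$$
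\omega_L(t)=\omega_A(t)\exp\bigl(X_R(At)-R+O(1/T)\bigr)\qquad(|t|\le T).
$$
\end{prop}

\dem With sums over $e^A<p\le P$, the prime number theorem gives
$$
\log\frac{\omega_L(t)}{\omega_A(t)}=2\Re\sum\frac{f(p)}{p^{1/2+it}}+\Re\sum\frac{f(p)^2}{p^{1+2it}}-R+O(e^{-c\sqrt A}).
$$
By scaling, $X_R(At)=2\Re\int_A^Le^{-itu}u^{-1/2}d\tilde B(u)$ with $\tilde B$ a copy of $B$. Cut $(A,L]$ into intervals $I_j=(u_j,u_{j+1}]$ of length $\asymp\exp(-u_j^{1/3})$.

By Lindeberg's method, $\sum_{\log p\in I_j}f(p)p^{-1/2}$ is within $O((\sum_{\log p\in I_j}p^{-3/2})^{1/3})$ of a circular Gaussian with the same variance, in $L^1$ Wasserstein distance. That variance is $\int_{I_j}du/u+O(e^{-c\sqrt{u_j}})$. So the block sums can be coupled, independently in $j$, with the variables $\int_{I_j}u^{-1/2}d\tilde B$. The total $L^1$ error is $O(e^{-c\sqrt A})$.

Three errors remain. One is the sum involving $f(p)^2$. The others come from replacing $e^{-itu}$ by $e^{-itu_j}$ on each $I_j$, in the sum over primes and in the stochastic integral. By orthogonality, each error and its derivative in $t$ have second moment $\ll(1+t^2)\exp(-A^{1/3})$. Their suprema over $|t|\le T$ thus have mean $\ll T^2\exp(-\frac12A^{1/3})\ll T^{-2}$. Apply Markov's inequality.\fin

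Part \textit{(iii)} of the next proposition is a form of the concentration theorem of \cite{HSX}.

\begin{prop}\label{p7}
Let $M=\mu([0,y])/(yv)$ and $E=\{t:\omega_L(t)>yL\exp(-\ell^{1/10})\}$.

(i) $\E M^{2/3}\ll1$.

(ii) $\Pb(M\le1/\lambda)\ll\lambda^{-c}$ for $1\le\lambda\le e^w$.

(iii) If $y\to\infty$, then $\mu([0,ay])/(yv)\to a$ in probability, for each fixed $a>0$.

(iv) $\displaystyle\int_E\frac{y\,\mu(dt)}{y^2+t^2}\le v\ell^{-1/5}$, except with probability $O(\ell^{-1/10})$.
\end{prop}

\dem Each part uses Proposition \ref{p6} with a suitable $A$, followed by Proposition \ref{p5} conditionally on the primes up to $e^A$. In every case $R\sim\ell$, and we may assume that $\lambda$ is large. The factors of $\omega_A$ are Poisson kernels, so
$$
\omega_A(t)=\sum_{(m,n)=1}\frac{f(m)\overline{f(n)}}{\sqrt{mn}}\Bigl(\frac nm\Bigr)^{it},\qquad
\E\,\omega_A(t)^2=\E\,\omega_A(t)^{-1}=\prod_{p\le e^A}\frac{p+1}{p-1}\ll A^2,
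$$
where $m,n$ are $e^A$-smooth. It follows that
\begin{equation}\label{var}
\Var\Bigl(\frac1y\int_0^y\omega_A\Bigr)\ll\sum_m\frac1m\sum_{n>m}\frac1{n(1+y\log(n/m))^2}\ll\frac Ay.
\end{equation}

\textit{(i)} It suffices to show $\Pb(M>\lambda)\ll\lambda^{-3/4}$. For $\lambda>\ell^2$ this follows from $\E M=1/v$. Otherwise take $A=(\log\lambda y)^8$, $Y=Ay$ and $b=2\log\lambda y$. Except with probability $O(1/\lambda)$,
$$
\mu([0,y])\ll\frac1A\int_0^Y\omega_A(t/A)\,\nu_b^+(dt).
$$
The right side has mean $\ll y\Pi_R(b)\ll yv\log\lambda$, and Markov's inequality applies.

\textit{(ii)} Let $Y=Ay$. Suppose that $\omega\ge0$ is supported in $[0,Y]$, depends only on the primes up to $e^A$, and satisfies
\begin{equation}\label{wt}
\int\omega\ge Y/2,\qquad\int\omega^2\le Y^{9/8}.
\end{equation}
Proposition \ref{p5} with $b=\frac12\log Y$ gives $\int\omega\,d\nu\gg Yv$, except with probability $O(Y^{-1/8})$.

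If $\lambda\le y$, take $A=(\log y)^8$ and $\omega(t)=\omega_A(t/A)$ on $[0,Y]$. By the moment bounds above, \eqref{wt} fails with probability $O(y^{-c})$. So $M\gg1$, except with probability $O(\lambda^{-c})$.

If $\lambda>y$, take $A=\lambda^{1/4}$, and let $\omega$ be the indicator of $\{t\in[0,Y]:\omega_A(t/A)\ge A^{-3}\}$. Since $\E\omega_A^{-1}\ll A^2$, \eqref{wt} fails with probability $O(1/A)$. So $M\gg A^{-3}=\lambda^{-3/4}$, except with probability $O(\lambda^{-c})$.

\textit{(iii)} Take $A=(\log y)^8$, $Y=aAy$, $\omega(t)=\omega_A(t/A)$ on $[0,Y]$, and $b^\pm=\log y\pm4\log A$. With probability tending to $1$ we have $\int\omega=(1+o(1))Y$ by \eqref{var}, also $\int\omega^2\le YA^3$, and $\nu=\nu^+_{b^+}$ on $[0,Y]$. The two integrals $\int\omega\,d\nu^-_{b^-}\le\int\omega\,d\nu^+_{b^+}$ then both have conditional mean $(1+o(1))Yv$. So their difference is $o(Yv)$ in probability. The smaller one has conditional variance $o(Y^2v^2)$, by Proposition \ref{p5}\,\textit{(iii)}. Hence $\int\omega\,d\nu=(1+o(1))Yv$ in probability, as required.

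\textit{(iv)} Take $A=\ell^{12}$, $Y=Ay\ell$ and $b=\log(Y\ell^5)$. The points with $|t|>y\ell$ or $\omega_A(t)>\ell^{25}$ contribute $O(1/\ell)$ to the mean of the integral. Outside an event of probability $O(1/\ell)$, the coupling holds and $\nu=\nu_b^+$ on $[-Y,Y]$. Then $\omega_L(t)\asymp\omega_A(t)e^{W_R(At)}L/A$ for $|t|\le y\ell$, so every other point of $E$ satisfies
$$
b-2\ell^{1/10}\le W_R(At)\le b+2\log(1+R).
$$
Condition at time $R/2$. The probability that a Brownian motion respects the upper barrier and ends in this window is then seen to be $\ll\Pi_{R/2}(b)\,\ell^{1/10}R^{-1/2}\ll v\ell^{-1/3}$. This bounds the mean contribution of these points, and Markov's inequality finishes the proof.\fin

\section{Convergence and logarithmic moments of $Z_N$}\label{s6}

We can now prove Proposition \ref{p1}. By subharmonicity and Montel's theorem, \textit{(ii)} implies tightness, so for \textit{(i)} it is enough to treat linear combinations of values. Also \textit{(ii)} controls $\log^+|Z_N(x)|$, so in \textit{(iii)} only $\log^-$ matters.

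Fix distinct $z_j\in\Hp$ and complex $\lambda_j$, finitely many and not all zero. Put $\phi(u)=\sum\lambda_je^{-z_ju}$ for $u\ge0$ and $\phi(u)=0$ for $u<0$. Then $\hat\phi(t)=\int\phi(u)e^{-itu}du=\sum\lambda_j/(z_j+it)$, and
$$
S:=\sqrt v\sum_j\lambda_jZ_N(z_j)=\sum_nf(n)\sqrt{y/n}\ \phi\bigl(y\log(N/n)\bigr).
$$
After passing to subsequences, there are three cases. In the first two, $v\to1$ and $\E|Z_N(z)|^2\ll1$, which gives \textit{(ii)}.

\medskip\noindent\textbf{First case: $y=N$.} We have
$$
\sqrt v\,Z_N(z)=\sum_{0\le j<N}f(N-j)(1-j/N)^{Nz-1/2}.
$$
The coefficients tend to $e^{-jz}$, and for large $N$ they are dominated by $e^{-j\Re z/2}$. For fixed integers $e_0,\dots,e_k$, not all zero, the rational function $\prod(X-j)^{e_j}$ is not constant. So it differs from $1$ at $X=N$ for large $N$, and then $\E\prod f(N-j)^{e_j}=0$. By Weyl's criterion $(f(N-j))_{j\le k}\to(\epsilon_j)_{j\le k}$ in law. This gives \textit{(i)}. Proposition \ref{p2}\,\textit{(ii)} with bounded $H$ gives \textit{(iii)}.

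\medskip\noindent\textbf{Second case: $y>e^{\ell^2}$ and $H=N/y\to\infty$.} The coefficients of $S$ are $\ll H^{-1/2}e^{-c(N-n)/H}$, and the sum of their squared moduli tends to $\int|\phi|^2$. With $K=H\log H$, the terms $n\le N-K$ have variance $O(H^{-c})$. For the other terms, Proposition \ref{p3}\,\textit{(i)} gives $\Delta\ll_C(\log H)^{-C}$ for every $C$, because $y>(\log N)^\ell$. This proves \textit{(i)}, and also
$$
\Pb(|Z_N(x)|\le\eps)\ll_C\eps+(\log H)^{-C}.
$$
Proposition \ref{p2}\,\textit{(ii)} gives $\|\log^-|Z_N(x)|\|_{2k}\ll(\log H)^2$. Now Proposition \ref{p2}\,\textit{(iii)} yields \textit{(iii)}.

\medskip\noindent\textbf{Third case: $1\le y\le e^{\ell^2}$.} We use the notation of \S\ref{s5} and, as in \cite{Ha20,HSX}, condition on $(f(p))_{p\le P}$. Let $\theta=\prod_{p\le P}(1-1/p)\asymp1/L$. Let $\Rg$ be the set of integers $m>1$ with no prime factor up to $P$, and let $l$ run over the $P$-smooth integers. Then
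$$
S=\sum_{m\in\Rg\cup\{1\}}a_mf(m),\qquad a_m=\frac{G(\log(N/m))}{\sqrt m},\qquad
G(u)=\sqrt y\sum_l\frac{f(l)}{\sqrt l}\,\phi\bigl(y(u-\log l)\bigr).
$$
The conditional second moment of $S$ is $V=\sum|a_m|^2$. We have $\theta|\hat G(t)|^2=y^{-1}|\hat\phi(t/y)|^2\omega_L(t)$, so
$$
I:=\theta\|G\|_2^2=\frac1{2\pi y}\int|\hat\phi(t/y)|^2\mu(dt).
$$
Both $V$ and $I$ have bounded mean.

\smallskip\noindent\textit{The variance.} We claim that
\begin{equation}\label{VI}
\E|a_1|^2+\E|V-I|\ll e^{-w/3}.
\end{equation}
By Hildebrand \cite[Theorem 3]{Hi}, for $\sqrt N\le X\le N$ the $P$-smooth integers in $(X,X+X/y]$ have density asymptotic to Dickman's function at $\log X/L$, which is $O(e^{-w/2})$. The terms $l\le\sqrt N$ contribute $O(N^{-c})$ to $\E|a_1|^2$. This bounds the first term.

Let $\eta=P^{-1/2}$. For $0\le h\le2\eta$, orthogonality gives
\begin{equation}\label{shift}
\E\sum_{m\in\Rg}\frac{|G(\log\frac Nm+h)-G(\log\frac Nm)|^2}m
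\le\sum_n\frac yn\Bigl|\phi\bigl(y\log\tfrac Nn+yh\bigr)-\phi\bigl(y\log\tfrac Nn\bigr)\Bigr|^2\ll y\eta.
\end{equation}
Averaging over $0\le h\le\eta$, we find that $V-|a_1|^2$ differs from $\int|G|^2\Theta$ by $O(\sqrt{y\eta})$ in $L^1$, where
$$
\Theta(u)=\frac1\eta\sum_{\substack{m\in\Rg\\0\le u-\log(N/m)\le\eta}}\frac1m.
$$
When this sum is not empty, $m$ runs through an interval of length $\gg\sqrt P$. The upper bound sieve therefore gives $\Theta\ll\theta$ everywhere. For $u\le\frac12\log N$ the length is at least $P^{(w-1)/2}$, and the fundamental lemma of the sieve gives $\Theta(u)=\theta(1+O(e^{-w/3}))$. For larger $u$, Rankin's bound gives
$$
\theta\int_{\frac12\log N}^\infty\E|G|^2\ll N^{-c}+\theta\sum_{l>N^{1/3}}\frac1l\ll e^{-w/3}.
$$
This proves \eqref{VI}.

Cut the integral for $I$ into the intervals $[jy,(j+1)y]$. Proposition \ref{p7}\,\textit{(i)} gives
$$
\E(I/v)^{2/3}\ll\sum_j(1+j^2)^{-2/3}\ll1.
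$$
With \eqref{VI} and the conditional Jensen inequality, $\E|S/\sqrt v|^{4/3}\le\E(V/v)^{2/3}\ll1$. These estimates are locally uniform in the $z_j$, so \textit{(ii)} follows.

The same series shows that large $|j|$ contribute negligibly. In regime (b), Proposition \ref{p7}\,\textit{(iii)} and approximation of $|\hat\phi|^2$ by step functions give $V/v\to\frac1{2\pi}\int|\hat\phi|^2dt$ in probability. In regime (a) we have $v\sim(\pi\log L)^{-1/2}$, so $V/v\to\frac{\sqrt\pi}{2\pi}\int|\hat\phi|^2d\mu_\infty$ in probability.

\smallskip\noindent\textit{The conditional law.} For $\Psi\in L^2(\mathbb R)$, define a sequence supported on $\Rg$ by
$$
(\Tr\Psi)_m=\frac1{\eta^2\sqrt m}\int_0^\eta\!\!\int_0^\eta\Psi\bigl(\log(N/m)+h+h'\bigr)\,dh\,dh'.
$$
Then
\begin{equation}\label{op}
\|\Tr\Psi\|^2\ll\theta\|\Psi\|_2^2,\qquad\|\Tr\Psi\|_\infty^2\le\eta\|\Psi\|_2^2,\qquad\Gamma(\Tr\Psi)\ll\theta\|\hat\Psi\|_\infty.
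\end{equation}
The first two bounds follow from the Cauchy--Schwarz inequality, $\Theta\ll\theta$ and $m>P$. For the third, attach to a sequence $\alpha$ on $\Rg$ the function
$$
F_\alpha(u)=\eta^{-1}\sum_a\alpha_aa^{-1/2}\,\mathbf 1_{[0,\eta]}(u+\log a).
$$
In the same way $\|F_\alpha\|_2^2\ll\theta\|\alpha\|^2$. By Plancherel's theorem,
$$
\Bigl|\sum_{a,r}\alpha_a\alpha'_r(\Tr\Psi)_{ar}\Bigr|
=\Bigl|\iint\Psi(\log N+u+u')F_\alpha(u)F_{\alpha'}(u')\,du\,du'\Bigr|
\le\|\hat\Psi\|_\infty\|F_\alpha\|_2\|F_{\alpha'}\|_2 .
$$

We now remove the set $E$ of Proposition \ref{p7}. Define $G_1$ by $\hat G_1=\hat G\,\mathbf 1_{\mathbb R\setminus E}$, so that
$$
\theta^2\|\hat G_1\|_\infty^2\ll\exp(-\ell^{1/10}),\qquad\theta\|G-G_1\|_2^2\ll\int_E\frac{y\,\mu(dt)}{y^2+t^2}.
$$
Let $\chi$ be the trapezoid function equal to $1$ on $[0,2\log N]$ and supported on $[-\log N,3\log N]$. Then $\|\hat\chi\|_1\ll1$. Also $\Tr(\chi G)=\Tr G$, since $G$ vanishes on the negative axis. Put $b=\Tr(\chi G_1)$. It is supported on integers $m\le2N^2$ in $\Rg$, which have at most $3w$ prime factors. By \eqref{VI}, \eqref{shift}, \eqref{op} and Proposition \ref{p7}\,\textit{(iv)}, outside an event of probability $O(\ell^{-1/10})$ we have
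$$
\|a-b\|^2\ll v\ell^{-1/5},\qquad\Gamma(b)^2+\|b\|_\infty^2\ll\exp(-\ell^{1/10}).
$$
Suppose in addition that $V\ge v\ell^{-1/10}$. Then $\|a-b\|^2\ll\ell^{-1/10}V$, and Proposition \ref{p3}\,\textit{(ii)} applies to $b$ with $d=3w$ and $\eps\ll\ell\exp(-\frac12\ell^{1/10})$. Treating $a-b$ by Chebyshev's inequality, we obtain
\begin{equation}\label{clt}
\sup_s\Bigl|\Pb\Bigl(\sqrt{2/V}\,\Re S\le s\Bigm|(f(p))_{p\le P}\Bigr)-\frac1{\sqrt{2\pi}}\int_{-\infty}^se^{-u^2/2}du\Bigr|\ll\ell^{-1/30}.
\end{equation}
If instead $V<v\ell^{-1/10}$, then $S/\sqrt v$ has conditional second moment $o(1)$. Altogether
$$
\E\exp(i\Re S/\sqrt v)=\E\exp(-V/4v)+o(1).
$$
With the limits found for $V/v$, this proves \textit{(i)}.

\smallskip\noindent\textit{Logarithmic moments.} Take $\phi(u)=e^{-xu}$ for $u\ge0$, so that $S=\sqrt v\,Z_N(x)$ and $I\gg vM$. Proposition \ref{p7}\,\textit{(ii)} and \eqref{VI} give
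\begin{equation}\label{low}
\Pb(V\le v/\lambda)\ll\lambda^{-c}\qquad(1\le\lambda\le e^{w/10}).
\end{equation}
For primes $m\in(N-N/2y,N]$, only $l=1$ contributes to $a_m$, and $|a_m|^2\gg y/N$. By the prime number theorem, $V\gg1/\log N$ always. Hence $\E(\log^-(V/v))^{2k}\ll1+\ell^{2k}e^{-cw}\ll1$.

Conditionally, $S/\sqrt V$ is a polynomial of degree at most $w$ and norm $1$. So Proposition \ref{p2}\,\textit{(i)} gives $\|\log^-|Z_N(x)|\|_{2k}\ll w^2$. On the other hand, \eqref{clt} and \eqref{low} give
$$
\Pb(|Z_N(x)|\le\eps)\ll\Pb\bigl(V\le v\max(\eps,\ell^{-1/10})\bigr)+\sqrt\eps+\ell^{-1/30}\ll\eps^c+\ell^{-c}.
$$
By Proposition \ref{p2}\,\textit{(iii)}, $\E(\log^-|Z_N(x)|)^k\ll1+\ell^{-c}w^{2k}\ll1$. This is \textit{(iii)}.\fin

\section{Smallest zeros of the Steinhaus power series}\label{s7}

It remains to study $\Lambda$. For fixed $r<1$, Jensen's formula bounds the number of zeros in $|q|\le r$ deterministically. Let $g(q)=\sum_{j\ge1}\epsilon_jq^j$. Conditioning on all variables but $\epsilon_1$ shows that $|g(r)|\ne1$ almost surely. Then $|g|=1$ at only finitely many points of the circle $|q|=r$, and almost surely $g\ne-\epsilon_0$ at each of them. So there is almost surely no zero on that circle, and $\Lambda$ is continuous.

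Dividing by $\epsilon_0$, write the series as $1-\sum_{j\ge1}e^{i\alpha_j}q^j$, with $\alpha_j$ independent and uniform in $[-\pi,\pi]$. At a zero $q=|q|e^{i\vartheta}$,
\begin{equation}\label{edge}
\frac{2|q|-1}{1-|q|}=\sum_{j\ge1}|q|^j\bigl(1-\cos(\alpha_j+j\vartheta)\bigr).
\end{equation}
In particular $|q|\ge\frac12$. Let $J=\lfloor\log(1/\delta)/\log2\rfloor$. If $|q|<\frac12+\delta$, then \eqref{edge} gives $\alpha_j+j\vartheta=O(\sqrt{2^j\delta})$ modulo $2\pi$. Hence $\alpha_j-j\alpha_1=O(\sqrt{2^j\delta})$ modulo $2\pi$ for $2\le j\le J$. Therefore $\Lambda(\frac12+\delta)\le2^{-J^2/4+O(J)}$.

Conversely, fix a small $\kappa>0$, and suppose that $\alpha_j^2\le\kappa2^j\delta/j^2$ for all $j$. This event has probability $2^{-J^2/4+O(J\log J)}$. On $|q|\le\frac35$ the series then differs from $(1-2q)/(1-q)$ by $O(\sqrt{\kappa\delta})$. By Rouch\'e's theorem it has a zero $q=\frac12+O(\sqrt{\kappa\delta})$. For this zero and small $\delta$, the right side of \eqref{edge} is
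$$
\ll\sum_{j\le\delta^{-1/2}}2^{-j}(\alpha_j^2+j^2\vartheta^2)+(3/5)^{\delta^{-1/2}}\ll\kappa\delta.
$$
So $|q|<\frac12+\delta$ if $\kappa$ is small enough, and $\Lambda(\frac12+\delta)\ge2^{-J^2/4+O(J\log J)}$. This completes the proof of Theorem \ref{t2}.\fin

{\small
\begin{thebibliography}{99}
\bibitem{BV} M. Balazard and O. Vel\'asquez Casta\~n\'on, Sur l'infimum des parties r\'eelles des z\'eros des sommes partielles de la fonction z\^eta de Riemann, \textit{C. R. Math.} 347 (2009), 343--346.
\bibitem{BFFW} P. Borwein, G. Fee, R. Ferguson and A. van der Waall, Zeros of partial sums of the Riemann zeta function, \textit{Experiment. Math.} 16 (2007), 21--40.
\bibitem{BDIM} D. Buraczewski, C. Dong, A. Iksanov and A. Marynych, Limit theorems for random Dirichlet series, arXiv:2211.00145.
\bibitem{CW} A. Carbery and J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$, \textit{Math. Res. Lett.} 8 (2001), 233--248.
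\bibitem{Du} E. Dubon, Zero-density concentration for Dirichlet polynomials, arXiv:2609.17875.
\bibitem{GL} S. M. Gonek and A. H. Ledoan, Zeros of partial sums of the Riemann zeta-function, \textit{Int. Math. Res. Not.} (2010), 1775--1791.
\bibitem{GW} O. Gorodetsky and M. D. Wong, On the limiting distribution of sums of random multiplicative functions, arXiv:2508.12956.
\bibitem{Hae} E. Haeusler, On the rate of convergence in the central limit theorem for martingales with discrete and continuous time, \textit{Ann. Probab.} 16 (1988), 275--299.
\bibitem{Ha13} A. J. Harper, On the limit distributions of some sums of a random multiplicative function, \textit{J. reine angew. Math.} 678 (2013), 95--124.
\bibitem{Ha20} A. J. Harper, Moments of random multiplicative functions, I, \textit{Forum Math. Pi} 8 (2020), e1.
\bibitem{HSX} A. J. Harper, K. Soundararajan and M. W. Xu, Distribution of random multiplicative functions in short intervals, with proper normalization, arXiv:2606.29040.
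\bibitem{Hi} A. Hildebrand, On the number of positive integers $\le x$ and free of prime factors $>y$, \textit{J. Number Theory} 22 (1986), 289--307.
\bibitem{JT} B. Jessen and H. Tornehave, Mean motions and zeros of almost periodic functions, \textit{Acta Math.} 77 (1945), 137--279.
\bibitem{Kr} M. Krishnapur, From random matrices to random analytic functions, \textit{Ann. Probab.} 37 (2009), 314--346.
\bibitem{Mont} H. L. Montgomery, Zeros of approximations to the zeta function, in \textit{Studies in Pure Mathematics}, Birkh\"auser, 1983, 497--506.
\bibitem{Mora} G. Mora, On the asymptotically uniform distribution of the zeros of the partial sums of the Riemann zeta function, \textit{J. Math. Anal. Appl.} 403 (2013), 120--128.
\bibitem{Na} F. L. Nazarov, Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type, \textit{St. Petersburg Math. J.} 5 (1994), 663--717.
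\bibitem{PV} Y. Peres and B. Vir\'ag, Zeros of the i.i.d. Gaussian power series: a conformally invariant determinantal process, \textit{Acta Math.} 194 (2005), 1--35.
\bibitem{SW} E. Saksman and C. Webb, The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line, \textit{Ann. Probab.} 48 (2020), 2680--2754.
\bibitem{SX} K. Soundararajan and M. W. Xu, Central limit theorems for random multiplicative functions, \textit{J. Anal. Math.} 151 (2023), 343--374.
\bibitem{Mov} Distribution of random multiplicative sums over short moving intervals, with proper normalization, arXiv:2612.44803.
\end{thebibliography}}

\end{document}
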